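\documentclass{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}

\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\EE}{{\mathbb{E}}}
\newcommand{\Reals}{{\mathbb{R}}}
\newcommand{\Ints}{{\mathbb{Z}}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{A note on quantum Sinai diffusion in the one-dimensional random hopping model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how wave packets spread in Dyson's random hopping chain and,
more generally, in the disordered Su--Schrieffer--Heeger chain at its
topological transition. The averaged $q$-th moment of the position is
bounded for $q<1$, is asymptotic to $\frac13\log\log t$ for $q=1$, and is
asymptotic to an explicit multiple of $(\log t)^{2q-2}$ for $q>1$. We also
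find the scaling limit of the averaged profile. The proof rests on
fractional moment bounds whose dependence on the energy is controlled up to
the critical point.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

The fractional moment method of Aizenman and Molchanov \cite{AM} takes a
particularly simple form in dimension one. Hamza, Sims and Stolz \cite{HSS}
remove the resonant denominator of the Green function by integrating over a
single coupling constant. What is left is a quotient of Pr\"ufer amplitudes,
whose fractional moments are negative moments of a product of transfer
matrices. These decay exponentially wherever Furstenberg's theorem applies,
and dynamical localization follows. The argument gives no information at a
critical energy, where the Lyapunov exponent vanishes. Such energies can
carry transport, as is known for random polymer models \cite{JSS,JS}.

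In this note we carry the approach of \cite{HSS} up to the critical energy
$E=0$ of Dyson's chain with random hopping \cite{Dyson}, and use it to settle
the question of how fast wave packets spread in this model. The spectrum is
pure point \cite{DSS}, and fractional moments decay exponentially at every
non-zero energy \cite{Shapiro}. The singularity of the density of states at
zero was established in \cite{KV,DMSS1}, and the logarithmic vanishing of the
Lyapunov exponent in \cite{DMSS2}. On physical grounds, low energy
excitations are expected to travel a distance $\log^2t$ in time $t$, like
Sinai's random walk \cite{Fisher,BAK}. We know of no earlier proof of a sharp
transport law for this model.

We consider the operator in $\ell^2(\Ints)$ given by
\begin{equation} \label{eq:H}
(Hu)(n)=a_nu(n+1)+a_{n-1}u(n-1).
\end{equation}
The couplings $a_n$ are independent, with density $\rho_0$ for even $n$ and
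$\rho_1$ for odd $n$. Both densities are assumed to be of bounded variation,
hence bounded, and supported in an interval $[a_-,a_+]\subset(0,\infty)$. We
impose the criticality condition
\begin{equation} \label{eq:crit}
\EE\log a_0=\EE\log a_1,\qquad\mbox{and put}\qquad
\sigma^2=\tfrac12({\rm Var}\log a_0+{\rm Var}\log a_1)>0.
\end{equation}
Dyson's model is the case $\rho_0=\rho_1$. In general \eqref{eq:H} is the
Su--Schrieffer--Heeger chain, and \eqref{eq:crit} marks the transition
between its two topological phases. No assumption is made on the size of
$\sigma$.

For integers $R\ge0$ and real $q>0$ let
\begin{align*}
P_t(R)&=\frac12\sum_{y=0,1}\EE\sum_{|x-y|>R}
|\langle\delta_x,e^{-itH}\delta_y\rangle|^2,\\
M_q(t)&=\frac12\sum_{y=0,1}\EE\sum_{x\in\Ints}|x-y|^q\,
|\langle\delta_x,e^{-itH}\delta_y\rangle|^2.
\end{align*}
Let $Z$ be the hitting time of $1$ for a three-dimensional Bessel process
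started at $0$. Thus
\begin{equation} \label{eq:Z}
\EE e^{-\lambda Z}=\frac{\sqrt{2\lambda}}{\sinh\sqrt{2\lambda}},\qquad
\EE Z=\frac13,\qquad \EE Z^2=\frac7{45}.
\end{equation}
The profile of the wave packet is described by the function
$\Phi(r)=\frac12\EE(Z-r)_+$.

\begin{thm} \label{thm:profile}
{\rm (a)} We have
\[
\lim_{R\to\infty}\ \sup_{t\ge e}\
\left|R\,P_t(R)-\Phi\Big(\frac{\sigma^2R}{\log^2t}\Big)\right|=0.
\]
{\rm (b)} There are $c>0$ and $C<\infty$ such that for all $R\ge1$,
$y\in\Ints$ and $t\ge e$,
\begin{gather}
\EE\Big(\sup_{|g|\le1}\sum_{|x-y|>R}|\langle\delta_x,g(H)\delta_y\rangle|^2\Big)
\le\frac CR, \label{eq:sup}\\
P_t(R)\le\frac CR\,e^{-cR/\log^2t}+Ce^{-cR^{1/5}}. \label{eq:tail}
\end{gather}
The supremum in \eqref{eq:sup} runs over Borel functions.
\end{thm}

Since $\Phi(0)=1/6$, the mean probability of having moved farther than $R$
is asymptotic to $1/(6R)$ for $1\ll R\ll\log^2t$, whatever the distribution
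of the couplings. In particular, the power in \eqref{eq:sup} is optimal.
Summing over $R$ gives the growth of all moments.

\begin{thm} \label{thm:moments}
For $0<q<1$ the moment $M_q(t)$ is bounded. As $t\to\infty$,
\[
M_1(t)\sim\frac13\log\log t,\qquad\quad
M_q(t)\sim\frac{\EE Z^q}{2(q-1)}\Big(\frac{\log t}{\sigma}\Big)^{2q-2}
\quad\mbox{for } q>1.
\]
In particular, the mean square displacement is asymptotic to
$\frac{7}{90}\,\sigma^{-2}\log^2t$.
\end{thm}

No time average is taken in these results. The threshold $q=1$ differs from
the value $2$ proposed heuristically in \cite{KL}. The relevant length for
states of energy $E$ is $\log^2|E|$, which is much larger than the inverse
Lyapunov exponent. This length enters through the following quantitative
form of localization. We write $\psi$ for real normalized eigenfunctions and
$E_\psi$ for their eigenvalues.

\begin{thm} \label{thm:loc}
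Almost surely $H$ has simple pure point spectrum. For all $\Gamma\ge1$ and
$x,y\in\Ints$,
\begin{equation} \label{eq:loc}
\EE\sum_{\psi:\,|E_\psi|>e^{-\Gamma}}|\psi(x)\psi(y)|
\le Ce^{\Gamma}e^{-c|x-y|/\Gamma^2}.
\end{equation}
\end{thm}

The picture behind our results is that of Fisher's renormalization group
\cite{Fisher}, where the law of $Z$ already appears. The couplings define a
random walk, and a small eigenvalue belongs to a pair consisting of a maximum
and a minimum of this walk. The particle oscillates between these two points.
Rigorous versions of such a correspondence between extrema and small
eigenvalues were given for the generator of Sinai's walk in \cite{BF} and for
Witten Laplacians in \cite{LNV}. For unitary dynamics one has to exclude, in
addition, resonances between different pairs at all times, and to bound the
contribution of all higher energies. This is where the method of \cite{HSS}
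is needed.

Section~\ref{sec:Furst} contains the negative moment bound, and
Theorem~\ref{thm:loc} is derived from it in Section~\ref{sec:loc}. Parts (b)
and (a) of Theorem~\ref{thm:profile} are proven in Sections~\ref{sec:upper}
and~\ref{sec:limit}, the latter ending with the proof of
Theorem~\ref{thm:moments}. Some consequences and limitations are discussed in
Section~\ref{sec:remarks}. An Appendix provides the facts we use about zero
energy and about Brownian motion.

For an interval $J\subset\Ints$ we denote by $1_J$ its characteristic
function and by $H_J$ the restriction of $H$ to $\ell^2(J)$. The letters $c$
and $C$ stand for positive constants which depend only on $\rho_0$ and
$\rho_1$.

\section{Furstenberg near the critical energy} \label{sec:Furst}

Let $0<|E|\le2a_+$. For a solution of $Hu=Eu$ put
$v_n=(u(n+1),a_nu(n))^t$. Then $v_n=T_nv_{n-1}$, where
\[
T_n=\begin{pmatrix}1/a_n&0\\0&a_n\end{pmatrix}
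\begin{pmatrix}E&-1\\1&0\end{pmatrix}\in SL(2,\Reals).
\]
The norm $\|v_n\|$ is the Pr\"ufer amplitude. The matrices $T_n^{\pm1}$ are
uniformly bounded. The following estimate takes the place of Lemma~3.1 of
\cite{HSS}.

\begin{thm} \label{thm:neg}
For all $0<|E|\le2a_+$, $k\in\Ints$, $n\ge1$ and unit vectors
$v\in\Reals^2$,
\[
\EE\|T_{k+n}\cdots T_{k+1}v\|^{-1/4}
\le\frac C{|E|}\exp\Big(-\frac{cn}{1+\log^2|E|}\Big).
\]
\end{thm}

Two facts go into the proof. A positive fraction of all blocks of length
about $\log^2|E|$ have a transfer matrix whose norm is a high power of
$1/|E|$. Moreover, averaging over a few couplings prevents cancellations
between blocks at the price of a fixed power of $1/|E|$.

Define the walk $S$ by
\begin{equation} \label{eq:S}
S_0=0,\qquad S_{n+1}-S_n=(-1)^n\log a_n\quad(n\in\Ints).
\end{equation}
By \eqref{eq:crit} and Donsker's theorem,
$x\mapsto S_{\lfloor Rx\rfloor}/(\sigma\sqrt R)$ converges in law to a
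standard two-sided Brownian motion. Let $m=m(\Gamma)=2\lceil\Gamma^2\rceil$
and $\kappa=12\Gamma/m$. An interval $J=[k,l]$ of cardinality $m$, with $k$
even, is called a \emph{$\Gamma$-barrier} if
\[
|S_n-S_k-\kappa(n-k)|\le\Gamma/8\qquad\mbox{for all }n\in J.
\]
This condition involves only $a_k,\dots,a_{l-1}$.

\begin{lem} \label{lem:barrier}
There are $\Gamma_0$ and $p_0>0$ such that for $\Gamma\ge\Gamma_0$ each such
interval is a $\Gamma$-barrier with probability at least $p_0$. If $J$ is a
$\Gamma$-barrier and $|E|\le e^{-\Gamma}$, then
\begin{equation} \label{eq:barrier}
|(H_J-E)^{-1}(x,y)|\le2e^{\Gamma/4-\kappa|x-y|}\quad(x,y\in J),
\qquad\quad\|T_l\cdots T_k\|\ge e^{11\Gamma}.
\end{equation}
\end{lem}

\begin{proof}
The first claim follows from Donsker's theorem, since Brownian motion stays
in a given tube around a straight line with positive probability. On a
barrier, Lemma~\ref{lem:inverse} gives
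$|H_J^{-1}(x,y)|\le e^{\Gamma/4-\kappa|x-y|}$, and therefore
\[
|H_J^{-j-1}(x,y)|\le m^je^{(j+1)\Gamma/4-\kappa|x-y|}\qquad(j\ge0).
\]
For large $\Gamma$ we have $|E|me^{\Gamma/4}\le1/2$, so the Neumann series
yields the first bound in \eqref{eq:barrier}. The solution with
$v_{k-1}=(1,0)^t$ satisfies $(H_J-E)1_Ju=-a_lu(l+1)\delta_l$. Hence
$1=a_l|u(l+1)|\,|(H_J-E)^{-1}(k,l)|$, which gives the second bound.
\end{proof}

\begin{lem} \label{lem:phase}
There is $C_1\ge2a_+$ such that for all $n$, all unit vectors $v$ and all
non-random $M\in SL(2,\Reals)$,
\[
\EE\|MT_{n+4}T_{n+3}T_{n+2}T_{n+1}v\|^{-1/4}\le\frac{C_1}{|E|}\,\|M\|^{-1/4}.
\]
\end{lem}

\begin{proof}
Let $z_j\in\Reals\cup\{\infty\}$ be the ratio of the first to the second
component of $T_{n+j}\cdots T_{n+1}v$. Then
$z_j=a_{n+j}^{-2}(E-1/z_{j-1})$. Given $z_{j-1}$, either $z_j$ is a fixed
element of $\{0,\infty\}$, or $\log|z_j|$ has a density bounded by $C$. It
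follows that
\[
\PP(|E-1/z_j|\le\varepsilon)\le C\varepsilon/|E|\qquad(j\ge1,\ \varepsilon>0).
\]
Let $\varepsilon$ be small. If $|z_4|\le\varepsilon$, then
$|E-1/z_3|\le C\varepsilon$. If $|z_4|\ge1/\varepsilon$, then
$|z_3|\le C\varepsilon$ and thus $|E-1/z_2|\le C\varepsilon$. So
$w=T_{n+4}\cdots T_{n+1}v$ makes an angle less than $\varepsilon$ with a
coordinate axis with probability at most $C\varepsilon/|E|$.

Let $d$ be the modulus of the sine of the angle between $w$ and the direction
which is most contracted by $M$. We claim that
$\PP(d\le\varepsilon)\le C\sqrt\varepsilon/|E|$. If that direction is within
$\sqrt\varepsilon$ of an axis, this follows from what we just showed.
Otherwise $d\le\varepsilon$ confines $\log|z_4|$ to an interval of length
$C\sqrt\varepsilon$, and the claim follows from the bound on the density.
Consequently $\EE d^{-1/4}\le C/|E|$. Since
$\|Mw\|\ge d\,\|M\|\,\|w\|$ and $\|w\|\ge c$, the lemma follows.
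\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
Put $K=C_1/|E|\ge1$. We first show that there are $p_1>0$, independent of
$E$, and an even integer $m\le C(1+\log^2|E|)$ such that
\begin{equation} \label{eq:large}
\PP\big(\|T_{m-1}\cdots T_0\|\ge(2K^2)^4\big)\ge p_1.
\end{equation}
For $|E|$ below some $E_1>0$ this is Lemma~\ref{lem:barrier} with
$\Gamma=\log(1/|E|)$. For fixed $E$ with $|E|\ge E_1$, consider the semigroup
generated by the matrices $T_1T_0$, with couplings in the supports of
$\rho_1$ and $\rho_0$. If it were bounded, its closure would be a compact
group. Changing only $a_1$, we see that this group would contain a matrix
${\rm diag}(\lambda,1/\lambda)$ with $\lambda>1$, which is impossible. Thus
some product has norm larger than $(2C_1^2/E_1^2)^4$. This persists for
nearby energies and couplings, and \eqref{eq:large} follows by compactness of
$\{E_1\le|E|\le2a_+\}$.

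Dropping at most one factor, we may assume that $k+1$ is even. Divide the
indices $k+1,\dots,k+n$ into periods, each consisting of four \emph{spacer}
indices followed by a \emph{block} of $m$ indices. A period is called good if
the product over its block has norm at least $(2K^2)^4$. An incomplete last
period is dropped if it has fewer than four indices, and otherwise counts as
not good. Let $G$ be the number of good periods.

Condition on the couplings in the blocks. Group the periods into segments,
each of which is either one good period or a maximal run of other periods.
There are at most $2G+1$ segments. Condition also on all spacers except the
first four in each segment, and integrate over the remaining couplings with
Lemma~\ref{lem:phase}, starting from the last segment. A good segment
contributes a factor of at most $K/(2K^2)$. Any other segment contributes at
most $K$, since $\|M\|\ge1$. The conditional expectation is therefore at most
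$CK2^{-G}$. Finally, by \eqref{eq:large} and independence,
$\EE2^{-G}\le(1-p_1/2)^{n/(m+4)-2}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:loc}} \label{sec:loc}

As in \cite{HSS}, the resonance is absorbed by an average over the couplings
at one point, and the remaining quotient of Pr\"ufer amplitudes is
independent of these couplings.

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
We first prove \eqref{eq:loc} for $H_\Lambda$, where $\Lambda$ is a finite
interval. We may assume $y\ge x+3$. Let $v_n(E)$ belong to the non-trivial
solution which vanishes at the site to the left of $\Lambda$, and put
\[
r(E)=\|v_x(E)\|/\|v_{y-2}(E)\|.
\]
This does not depend on $a_{y-1}$ and $a_y$. Since $v_x$ is independent of
$T_{x+1},\dots,T_{y-2}$, Theorem~\ref{thm:neg} gives
\[
\EE\,r(E)^{1/4}\le\frac{C\varepsilon}{|E|}\quad
\mbox{for }e^{-\Gamma}<|E|\le2a_+,\qquad\mbox{where }
\varepsilon=e^{-c|x-y|/\Gamma^2}.
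\]
Each eigenfunction satisfies
$|\psi(x)|\le Cr(E_\psi)(|\psi(y-1)|+|\psi(y-2)|)$. We split the sum in
\eqref{eq:loc} according to whether $r(E_\psi)\le\varepsilon$ or not, and
apply the Schwarz inequality to both parts. This bounds the sum by
\[
C\varepsilon+\Big(\sum_{|E_\psi|>e^{-\Gamma}}\psi(y)^2\,
\varepsilon^{-1/4}r(E_\psi)^{1/4}\Big)^{1/2}.
\]
By Lemma~\ref{lem:average} below, the sum under the square root has
expectation at most $C\varepsilon^{3/4}e^\Gamma$. This proves
\eqref{eq:loc} for $H_\Lambda$, uniformly in $\Lambda$.

The passage to infinite volume is standard \cite{KS,AW}. The sum just
estimated is the total variation, on the open set $\{|E|>e^{-\Gamma}\}$, of
the spectral measure of $H_\Lambda$ for the pair $\delta_x,\delta_y$. By
lower semicontinuity and Fatou's lemma the same bound holds for $H$. It is
summable in $x$, so the RAGE theorem excludes continuous spectrum in this
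set, for every $\Gamma$. The eigenvalues are simple because the Wronskian is
constant. Thus the total variation equals the sum in \eqref{eq:loc}.
\end{proof}

It remains to supply the averaging lemma.

\begin{lem} \label{lem:average}
Let $\Lambda$ be a finite interval and $y\in\Lambda$. Let $F(E)\ge0$ be a
measurable function of $E$ and of the couplings other than $a_{y-1},a_y$,
with $F(0)=0$. Then, summing over the eigenfunctions of $H_\Lambda$,
\[
\EE\sum_\psi\psi(y)^2F(E_\psi)\le C\int\EE F(E)\,\frac{dE}{|E|}.
\]
\end{lem}

\begin{proof}
Extend $\psi$ by zero. The eigenvalue equation gives
\[
|E_\psi|\,\psi(y)^2\le a_+\sum_{n=y-1,y}|\psi(n)\psi(n+1)|.
\]
Let $n\in\{y-1,y\}$ with $n,n+1\in\Lambda$, and fix all couplings except
$a_n$. The eigenvalues are simple and analytic in $a_n$, with derivative
$2\psi(n)\psi(n+1)$. Also $\det(H_\Lambda-E)=D_1(E)-a_n^2D_2(E)$ with
non-zero polynomials $D_1,D_2$ which do not depend on $a_n$. Hence all but
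finitely many $E$ are eigenvalues for at most one $a_n>0$. The change of
variables $a_n\mapsto E_\psi$ now gives
\[
\int\sum_\psi2|\psi(n)\psi(n+1)|\,\frac{F(E_\psi)}{|E_\psi|}\,da_n
\le\int F(E)\,\frac{dE}{|E|}.
\]
As the densities are bounded, the lemma follows.
\end{proof}

We will also need a bound of Minami type on the logarithmic energy scale. The
idea of reducing it, in dimension one, to two independent Wegner estimates is
due to Klopp \cite{Klopp}.

\begin{cor} \label{cor:minami}
Let $I$ be a compact interval with $0\notin I$, and let
$\omega=\int_IdE/|E|$. The probability that $H_\Lambda$ has at least two
eigenvalues in $I$ is at most $C|\Lambda|^3\omega^2$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:average}, $H_J$ has an eigenvalue in $I$ with probability
at most $C|J|\omega$. Suppose that $H_\Lambda$, $\Lambda=[k,l]$, has two. Let
$x$ be minimal such that $H_{[k,x]}$ has an eigenvalue in $I$. By
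interlacing, $H_{[k,x-1]}\oplus H_{[x+1,l]}$ has an eigenvalue in $I$, and it
must belong to the second summand. For fixed $x$ the operators $H_{[k,x]}$
and $H_{[x+1,l]}$ are independent. Summing over $x$ gives the claim.
\end{proof}

\section{The upper bounds} \label{sec:upper}

The prefactor $e^\Gamma$ in \eqref{eq:loc} is too large when $\Gamma$ is
comparable to $\sqrt R$. In this section we remove it. The integer $R$ is
assumed to be large, and a quantity is called \emph{negligible} if it is
bounded by $Ce^{-cR^{1/5}}$.

Let $\Pi_\Gamma$ be the spectral projection of $H$ onto
$[-e^{-\Gamma},e^{-\Gamma}]$. By Lemma~\ref{lem:dyson},
\begin{equation} \label{eq:weight}
\EE\|\Pi_\Gamma\delta_y\|^2\le C/\Gamma^2\qquad(\Gamma\ge1).
\end{equation}
We set
\[
A=[-R^2,R^2],\qquad B=[-R^3,R^3],\qquad\Gamma_*=R^{2/3},\qquad\eta=e^{-R^{1/5}}.
\]
An eigenfunction of $H$ with $|E_\psi|>e^{-\Gamma_*}$ is called \emph{local}
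if $\|1_{B^c}\psi\|\le e^{-R}$, and \emph{remote} otherwise. By Bessel's
inequality there are at most $2|B|$ local eigenfunctions.

\begin{lem} \label{lem:isolate}
There is an event $\Omega_R$, whose complement has negligible probability, on
which the following hold.

{\rm (i)} $\sum_{\psi\ {\rm remote}}\|1_A\psi\|\le e^{-R}$.

{\rm (ii)} If $|\lambda|\ge2e^{-\Gamma_*}$, then at most one local
eigenfunction satisfies $|E_\psi-\lambda|\le\eta|\lambda|/3$. Let $Q$ be the
projection onto it, with $Q=0$ if there is none. For every $f$ supported in
$A$ with $\|f\|\le1$,
\begin{equation} \label{eq:quasi}
\|f-Qf\|\le\frac{3\|(H-\lambda)f\|}{\eta|\lambda|}+e^{-R}.
\end{equation}
\end{lem}

\begin{proof}
By Theorem~\ref{thm:loc}, the sum of $\|1_A\psi\|\,\|1_{B^c}\psi\|$ over all
$\psi$ with $|E_\psi|>e^{-\Gamma_*}$ has expectation at most $e^{-3R}$. With
probability at least $1-e^{-R}$ it is at most $e^{-2R}$, which implies (i).

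Suppose that two local eigenfunctions $\psi,\psi'$ have eigenvalues with
$|E-E'|<\eta|E|$. As $e^{-R}$ is much smaller than $\eta|E|$, the span of
$1_B\psi$ and $1_B\psi'$ is two-dimensional, and on it
$\|(H_B-E)f\|\le2\eta|E|\,\|f\|$. So $H_B$ has two eigenvalues within
$2\eta|E|$ of $E$. They lie in one of $C\Gamma_*/\eta$ fixed intervals with
$\int_IdE/|E|\le10\eta$. By Corollary~\ref{cor:minami} this has probability
at most $C\Gamma_*|B|^3\eta$, which is negligible. Excluding this event gives
the first claim in (ii).

The spectral component of $f$ outside
$\{|E-\lambda|\le\eta|\lambda|/3\}$ is bounded by the first term on the right
of \eqref{eq:quasi}. Inside this interval, all eigenfunctions other than the
one in the range of $Q$ are remote, and (i) applies.
\end{proof}

Let $\Gamma_0\le\Gamma\le\sqrt R$, and tile $\Ints$ by the blocks
$[km,(k+1)m-1]$ with $m=m(\Gamma)$. We call a site $y$
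\emph{$\Gamma$-enclosed} if each of the intervals $(y-R,y-R/2)$ and
$(y+R/2,y+R)$ contains a block which is a $\Gamma$-barrier.

\begin{lem} \label{lem:enclosed}
{\rm (i)} If $y$ is $\Gamma$-enclosed, there is an interval $J$ such that
\[
\{|x-y|\le R/2\}\subset J\subset\{|x-y|\le R\}\qquad\mbox{and}\qquad
\|[H,1_J]\,\Pi_\Gamma\|\le Ce^{-5\Gamma}.
\]
{\rm (ii)} We have
\[
\sum_{y=0}^{2R-1}\EE\big(\|\Pi_\Gamma\delta_y\|^2;\
y\mbox{ is not $\Gamma$-enclosed}\big)\le Ce^{-cR/\Gamma^2}.
\]
\end{lem}

\begin{proof}
(i) Let $z$ be one of the two middle sites of a barrier $[k,l]$. If
$|E_\psi|\le e^{-\Gamma}$, then
\[
(H_{[k,l]}-E_\psi)1_{[k,l]}\psi=-a_{k-1}\psi(k-1)\delta_k-a_l\psi(l+1)\delta_l,
\]
and \eqref{eq:barrier} gives
$|\psi(z)|\le Ce^{-5\Gamma}(|\psi(k-1)|+|\psi(l+1)|)$. Squaring and summing
over $\psi$, we get $\|\Pi_\Gamma\delta_z\|\le Ce^{-5\Gamma}$. Let $J$ extend
from the middle of the left barrier to the middle of the right one. Then
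$[H,1_J]$ involves only the four middle sites.

(ii) Fix a block $\Delta$. If a site of $\Delta$ is not enclosed, then one of
two families of blocks contains no barrier. These families depend only on
$\Delta$, do not include $\Delta$, and have at least $R/(2m)-3$ members each.
By Lemma~\ref{lem:barrier} this event has probability at most
$Ce^{-cR/\Gamma^2}$. By Lemma~\ref{lem:trace},
$\sum_{y\in\Delta}\|\Pi_\Gamma\delta_y\|^2$ is bounded by a random variable
which is independent of this event and has mean at most $C$. At most
$CR/\Gamma^2$ blocks meet $[0,2R)$, and this factor is absorbed by decreasing
$c$.
\end{proof}

The next lemma controls all energies above $e^{-\Gamma}$. Put
\[
D_y(R,\Gamma)=\sup_{|g|\le1}
\|1_{\{|x-y|>R\}}\,g(H)(1-\Pi_\Gamma)\delta_y\|^2.
\]

\begin{lem} \label{lem:high}
For $R^{1/4}\le\Gamma\le\sqrt R$ and all $y$,
\[
\EE D_y(R,\Gamma)\le\frac CR\,e^{-cR/\Gamma^2}+Ce^{-cR^{1/5}}.
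\]
\end{lem}

\begin{proof}
Let $\Gamma_j=2^{-j}\Gamma$, and let $n\ge0$ be minimal with
$\Gamma_n\le R^{1/4}$. By Theorem~\ref{thm:loc}, the energies
$|E|>e^{-\Gamma_n}$ make a contribution with negligible expectation. The
remaining energies are divided into the windows
\[
W_j=\{e^{-2\Gamma_j}<|E|\le e^{-\Gamma_j}\},\qquad1\le j\le n.
\]
We work on $\Omega_R$ and let $0\le y<2R$.

Suppose that $y$ is $\Gamma_j$-enclosed, and let $J$ be the interval from
Lemma~\ref{lem:enclosed}. Let $\psi$ be a local eigenfunction with
$E_\psi\in W_j$, and put $f=1_J\psi$. Then
$\|(H-E_\psi)f\|\le Ce^{-5\Gamma_j}\le Ce^{-3\Gamma_j}|E_\psi|$. Using
\eqref{eq:quasi} with $\lambda=E_\psi$, we find
\[
|\psi(y)|\,\|1_{\{|x-y|>R\}}\psi\|\le\|1_J\psi\|\,\|1_{J^c}\psi\|
=\|f-\langle\psi,f\rangle\psi\|\le C\eta^{-1}e^{-3\Gamma_j}+e^{-R}.
\]
This is negligible because $\Gamma_j\ge R^{1/4}/2$, and it remains so after
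summation over all local eigenfunctions. The remote ones contribute a
negligible amount by Lemma~\ref{lem:isolate}(i).

The windows for which $y$ is not enclosed are estimated by the norm of the
corresponding spectral projection of $\delta_y$. Up to terms with negligible
expectation, we arrive at
\[
D_y(R,\Gamma)\le2\sum_{j=1}^n\|\Pi_{\Gamma_j}\delta_y\|^2\,
1[y\mbox{ is not $\Gamma_j$-enclosed}].
\]
The expectation of $D_y$ depends only on the parity of $y$. We may therefore
average over $0\le y<2R$ and apply Lemma~\ref{lem:enclosed}(ii). Since
$\sum_je^{-cR/\Gamma_j^2}\le Ce^{-cR/\Gamma^2}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}(b)]
For bounded $R$ there is nothing to prove. The bound \eqref{eq:sup} follows
from Lemma~\ref{lem:high} and \eqref{eq:weight} with $\Gamma=\sqrt R$.

If $\log t>\sqrt R/2$, then \eqref{eq:tail} follows from \eqref{eq:sup}.
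Otherwise put $\Gamma=\max(\log t,R^{1/4})\le\sqrt R/2$. The contribution of
$(1-\Pi_\Gamma)\delta_y$ to $P_t(R)$ is bounded by Lemma~\ref{lem:high}. If
$y$ is $\Gamma$-enclosed, then Duhamel's formula and
Lemma~\ref{lem:enclosed}(i) give
\[
\|1_{J^c}e^{-itH}\Pi_\Gamma\delta_y\|
\le\|1_{J^c}\Pi_\Gamma\delta_y\|+Cte^{-5\Gamma}.
\]
The last term is negligible. Since $1_{J^c}\delta_y=0$, we also have
\[
\|1_{J^c}\Pi_\Gamma\delta_y\|^2=\|1_{J^c}(1-\Pi_\Gamma)\delta_y\|^2
\le D_y(\lfloor R/2\rfloor,\Gamma),
\]
and Lemma~\ref{lem:high} applies again. For sites which are not enclosed we
use the bound $\|\Pi_\Gamma\delta_y\|$, average over $0\le y<2R$, and apply
Lemma~\ref{lem:enclosed}(ii). Altogether,
$P_t(R)\le CR^{-1}e^{-cR/\Gamma^2}+Ce^{-cR^{1/5}}$, which implies
\eqref{eq:tail}.
\end{proof}

\section{The scaling limit} \label{sec:limit}

Let $w:\Reals\to\Reals$ be continuous. A pair $p<p'$ is a \emph{descending
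bar} of $w$ if there are $\alpha<p$ and $\beta>p'$ such that
\begin{gather*}
p\mbox{ is the unique maximizer of $w$ on }[\alpha,p'],\qquad w(\alpha)<w(p'),\\
p'\mbox{ is the unique minimizer of $w$ on }[p,\beta],\qquad w(\beta)>w(p).
\end{gather*}
A \emph{bar} is a descending bar of $w$ or of $-w$. Its \emph{height} is
$h=|w(p)-w(p')|$ and its \emph{length} is $p'-p$. For Brownian motion,
Lemma~\ref{lem:bars} states that
\begin{equation} \label{eq:intensity}
\EE\sum_{\rm bars}F(p,h,p'-p)=\int_\Reals\int_0^\infty\EE F(p,h,h^2Z)\,
\frac{dh}{h^3}\,dp
\end{equation}
for every Borel function $F\ge0$. The following deterministic statement,
whose proof we postpone, attaches a two-level system to each bar.

\begin{lem} \label{lem:pair}
Let $R\to\infty$ along a sequence. For each $R$ let couplings in $\Omega_R$
be given, such that $S_{\lfloor Rx\rfloor}/(\sigma\sqrt R)\to w(x)$ locally
uniformly. If $(p,p')$ is a bar of $w$ of height $h$, then for large $R$
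there are real orthonormal vectors $u,v$ and a number $E>0$ with
\[
Hu=Ev,\qquad Hv=Eu,\qquad E=e^{-(h+o(1))\sigma\sqrt R}.
\]
The measures $\sum_xu(x)^2\delta_{x/R}$ and $\sum_xv(x)^2\delta_{x/R}$
converge weakly to the unit masses at $p$ and $p'$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:profile}(a)]
The function $\Phi$ is continuous on $[0,\infty]$. It therefore suffices to
consider sequences $R\to\infty$ and $t=t_R\ge e$ with
$\log t/(\sigma\sqrt R)\to\theta\in[0,\infty]$, and to show that along a
subsequence
\begin{equation} \label{eq:goal}
RP_t(R)\to\int_0^\theta\PP(h^2Z>1)\,\frac{dh}{h^3}=\Phi(\theta^{-2}).
\end{equation}

\emph{Step 1: The disorder average contains a time average.} Let
$t_*=\min(tR^{-6},e^{R/2})$. We claim that
\begin{equation} \label{eq:time}
P_{t+s}(R)=P_t(R)+o(1/R)\qquad\mbox{uniformly for }0\le s\le t_*.
\end{equation}
Write $H=H_{\rm in}+H_{\rm out}$, where $H_{\rm in}$ contains the bonds which
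touch $B$. Let $H'=(1+s/t)H_{\rm in}+H_{\rm out}$, and define $P_t'(R)$ with
$H'$ in place of $H$. Since the densities have bounded variation, the laws of
$H$ and $H'$ differ by at most $C|B|s/t\le CR^{-3}$ in total variation. Hence
$|P_t'(R)-P_t(R)|\le CR^{-3}$.

On the other hand, $tH'=(t+s)H-sH_{\rm out}$. The span of the local
eigenfunctions is invariant under $H$, and on it $H_{\rm out}$ has norm at
most $C|B|^{1/2}e^{-R}$. By Duhamel's formula, $e^{-itH'}-e^{-i(t+s)H}$ has
norm at most $Ce^{-R/3}$ on this span. On $\Omega_R$ and for $y=0,1$, the
component of $\delta_y$ orthogonal to the span has norm at most
$\|\Pi_{\Gamma_*}\delta_y\|+e^{-R}$. Thus \eqref{eq:weight} gives
\[
\EE\|(e^{-itH'}-e^{-i(t+s)H})\delta_y\|^2\le CR^{-4/3}.
\]
It follows that $|P_t'(R)^{1/2}-P_{t+s}(R)^{1/2}|\le CR^{-2/3}$. Together
with \eqref{eq:sup} this proves \eqref{eq:time}.

\emph{Step 2: Reduction to low energies.} Let $\chi=1_{[0,2R)}$, and define a
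seminorm on bounded operators by
\[
N(U)^2=\sum_{y=0}^{2R-1}\sum_{|x-y|>R}|\langle\delta_x,U\delta_y\rangle|^2
\le\tr(\chi U^*U\chi).
\]
Then $2RP_t(R)=\EE N(e^{-itH})^2$. Fix $0<\varepsilon<1/\sigma$, and put
$\Pi=\Pi_{\varepsilon\sigma\sqrt R}$ and
\[
X_R=\tr(\chi\Pi\chi),\qquad
Y_R=\frac1{t_*}\int_0^{t_*}N(e^{-i(t+s)H}\Pi)^2\,ds\le X_R.
\]
By Step 1, Lemma~\ref{lem:high} and the triangle inequality,
\begin{equation} \label{eq:reduce}
\limsup_{R\to\infty}\big|(2RP_t(R))^{1/2}-(\EE Y_R)^{1/2}\big|
\le Ce^{-c/\varepsilon^2}.
\end{equation}

\emph{Step 3: The bars exhaust the low energy states.} By Skorokhod's
theorem we may realize the couplings for the different values of $R$ on one
probability space, so that the rescaled walks converge almost surely to a
Brownian motion $w$. By the Borel--Cantelli lemma, $\Omega_R$ almost surely
occurs for all large $R$.

Let $\mathcal B$ be the set of bars of $w$ which have height larger than
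$\varepsilon$ and an endpoint in $[0,2]$. Let $n_b\in\{1,2\}$ be the number of
endpoints of $b$ in $[0,2]$, and put $X=\sum_{b\in\mathcal B}n_b$. By
\eqref{eq:intensity}, $\EE X=2/\varepsilon^2$, so $\mathcal B$ is finite.
Also, almost surely no bar has an endpoint at $0$ or $2$, length $1$, or
height $\theta$.

Lemma~\ref{lem:pair} provides $u_b$, $v_b$ and $E_b$ for each
$b\in\mathcal B$. For large $R$ the eigenfunctions $(u_b\pm v_b)/\sqrt2$ of
different bars are not proportional, as they concentrate at different pairs
of points. Since the spectrum is simple, they are orthogonal. The projection
$\Pi'$ onto their span satisfies $\Pi'\le\Pi$ for large $R$, and
$\tr(\chi\Pi'\chi)\to X$. Hence $\liminf X_R\ge X$ almost surely.

But Lemma~\ref{lem:dyson} gives $\limsup\EE X_R\le2/\varepsilon^2=\EE X$. By
dominated convergence $\EE(X-X_R)_+\to0$, and therefore $X_R\to X$ in $L^1$.
Along a subsequence the convergence is almost sure, and then
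\begin{equation} \label{eq:exhaust}
\sup_{s\in\Reals}N(e^{-isH}(\Pi-\Pi'))^2\le X_R-\tr(\chi\Pi'\chi)\to0.
\end{equation}

\emph{Step 4: The dynamics of the pairs.} We have
\[
e^{-isH}\Pi'=\sum_{b\in\mathcal B}\Big(\cos(sE_b)(u_bu_b^t+v_bv_b^t)
-i\sin(sE_b)(u_bv_b^t+v_bu_b^t)\Big).
\]
After rescaling by $R$, the kernels $u_bu_b^t$ and $v_bv_b^t$ concentrate on
the diagonal, so their $N$-seminorms tend to zero. The kernels $u_bv_b^t$ and
$v_bu_b^t$ concentrate at the points $(p_b,p_b')$ and $(p_b',p_b)$, which are
all distinct. With \eqref{eq:exhaust} we get, uniformly in $s$,
\[
N(e^{-isH}\Pi)^2=\sum_{b\in\mathcal B}n_b\,1[p_b'-p_b>1]\,\sin^2(sE_b)+o(1).
\]
If $h_b>\theta$, then $(t+t_*)E_b\to0$. If $h_b<\theta$, then
$t_*E_b\to\infty$, and the average of $\sin^2(sE_b)$ over $[t,t+t_*]$ tends to
$1/2$. Thus, almost surely,
\[
Y_R\to\frac12\sum_{b\in\mathcal B}n_b\,1[p_b'-p_b>1,\ h_b<\theta].
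\]
Since $Y_R\le X_R$ and $X_R$ converges in $L^1$, the expectations converge as
well. By \eqref{eq:intensity},
\[
\EE Y_R\to2\int_\varepsilon^{\max(\varepsilon,\theta)}\PP(h^2Z>1)\,\frac{dh}{h^3}.
\]
We insert this into \eqref{eq:reduce} and let $\varepsilon\to0$ to obtain
\eqref{eq:goal}.
\end{proof}

We now give the postponed construction of the eigenfunctions.

\begin{proof}[Proof of Lemma~\ref{lem:pair}]
We treat a descending bar of $w$. For a descending bar of $-w$ one replaces
$S$ by $-S$ and interchanges even and odd sites.

We first adjust $\alpha$ and $\beta$. For small $\delta>0$ let $\alpha$ be
the last point before $p$ with $w=w(p')-\delta$, and $\beta$ the first point
after $p'$ with $w=w(p)+\delta$. The defining properties of the bar persist.
In addition, on $[\alpha,\beta]$ the function $w$ is minimal at $\alpha$ and
maximal at $\beta$. If $\delta$ is small enough, then
\begin{equation} \label{eq:unique}
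(p,p')\mbox{ is the only maximizer of }w(x)-w(y)\mbox{ over }
\alpha\le x\le y\le\beta.
\end{equation}
Indeed, among pairs with $x\le p'$ and $y\ge p$ this holds by definition. As
$\delta\downarrow0$, the point $\alpha$ increases to a limit $\alpha_0$. On
$[\alpha_0,p)$ we have $w(p')\le w<w(p)$. By compactness, the maximum of
$w(x)-w(y)$ over $\alpha_0\le x\le y\le p$ is less than $h$, and this remains
true for $\alpha$ close to $\alpha_0$. Pairs in $[p',\beta]$ are treated in
the same way.

Let $J=[k,l]$, where $k$ is even, $l$ is odd, $k/R\to\alpha$ and
$l/R\to\beta$. Fix a small $\varepsilon>0$. Let $U$ be the set of even sites
within $\varepsilon R$ of $Rp$, and $V$ the set of odd sites within
$\varepsilon R$ of $Rp'$. Below, $\gamma$ denotes positive numbers which may
depend on $w$ and $\varepsilon$ but not on $R$.

By Lemma~\ref{lem:inverse}, the $U\times V$ block of $H_J^{-1}$ has rank one.
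It equals $\mu^{-1}u_0v_0^t$ with unit vectors $u_0$ and $v_0$ supported in
$U$ and $V$, where
\[
\mu^{-2}=\sum_{x\in U}e^{2S_x}\sum_{y\in V}e^{-2S_y}=e^{2(h+o(1))\sigma\sqrt R}.
\]
By \eqref{eq:unique}, all entries outside this block and its transpose are
smaller than $\mu^{-1}$ by a factor $e^{-\gamma\sqrt R}$. Hence
\[
\|\mu H_J^{-1}-u_0v_0^t-v_0u_0^t\|\le e^{-\gamma\sqrt R}.
\]
It follows that $H_J$ has an eigenvalue $\lambda=\mu(1+o(1))$ with a
normalized eigenvector $f$ satisfying
$\|f-(u_0+v_0)/\sqrt2\|\le e^{-\gamma\sqrt R}$.

From $f=\lambda H_J^{-1}f$ we obtain
\[
|f(k)|\le\lambda\sum_{y\in J\ {\rm odd}}e^{S_k-S_y}|f(y)|.
\]
For $y\in V$ we have $e^{S_k-S_y}\le e^{-\gamma\sqrt R}$, because
$w(\alpha)<w(p')$. For the other odd $y$ we have
$|f(y)|\le e^{-\gamma\sqrt R}$ and $e^{S_k-S_y}\le e^{o(\sqrt R)}$, because
$w$ is minimal at $\alpha$. So $|f(k)|\le\lambda e^{-\gamma\sqrt R}$. The same
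argument, with $w(\beta)>w(p)$, bounds $|f(l)|$. Extending $f$ by zero, we
conclude that
\[
\|(H-\lambda)f\|\le\lambda e^{-\gamma\sqrt R}.
\]

For large $R$ we have $J\subset A$ and $\lambda\ge2e^{-\Gamma_*}$. By
Lemma~\ref{lem:isolate}(ii), $H$ has an eigenfunction $\psi$ with eigenvalue
$E=\lambda(1+o(1))$ and $\|\psi-f\|\to0$. Write $\psi=(u+v)/\sqrt2$, with $u$
supported on even and $v$ on odd sites. Then $Hu=Ev$ and $Hv=Eu$. Since
$E\ne0$, this forces $\|u\|=\|v\|=1$. Moreover, $\|u-u_0\|\to0$ and
$\|v-v_0\|\to0$. Letting $\varepsilon$ tend to zero slowly with $R$ completes
the proof.
\end{proof}

We close the section by summing over $R$.

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
We have $M_q(t)=\sum_{R\ge0}((R+1)^q-R^q)P_t(R)$. For $q<1$ this is bounded
by \eqref{eq:sup}. Put $\ell=\sigma^{-2}\log^2t$.

Let $q>1$. By Theorem~\ref{thm:profile}(b), the terms with $R<\delta\ell$ or
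$R>\ell/\delta$ contribute a multiple of $\ell^{q-1}$ which, in the limit
$t\to\infty$, vanishes with $\delta$. By part (a), the other terms form a
Riemann sum. Thus
\[
\lim_{t\to\infty}\frac{M_q(t)}{\ell^{q-1}}=q\int_0^\infty r^{q-2}\Phi(r)\,dr
=\frac{\EE Z^q}{2(q-1)}.
\]

Let $q=1$. By part (b), the terms with $R\le1/\delta$ or $R\ge\delta\ell$
have a bounded sum for each fixed $\delta$. For the other terms, part (a)
shows that $RP_t(R)$ is arbitrarily close to $\Phi(0)=1/6$ if $\delta$ is
small. Hence $M_1(t)\sim\frac16\log\ell\sim\frac13\log\log t$.
\end{proof}

\section{Remarks} \label{sec:remarks}

(i) Consider free fermions with one-particle Hamiltonian $H$, or equivalently
the XX spin chain with random bonds. Initially let exactly the sites $y\le k$
be occupied. The mean number of particles to the right of $k$ at time $t$ is
$\sum_{y\le k<x}|\langle\delta_x,e^{-itH}\delta_y\rangle|^2$. Its average over
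the disorder and over $k\in\{0,1\}$ equals $M_1(t)/2$, by periodicity of the
law and symmetry of the kernel. So the charge which leaks through a domain
wall is asymptotic to $\frac16\log\log t$, with a constant that does not
depend on the disorder.

(ii) Bounded variation of the densities was used only for \eqref{eq:time}.
For merely bounded densities, Theorem~\ref{thm:profile}(b) and
Theorem~\ref{thm:loc} are unchanged. Taking $t_*=t$ in the proof shows that
Theorem~\ref{thm:profile}(a) and Theorem~\ref{thm:moments} then hold for the
averages of $P_s$ and $M_q(s)$ over $t\le s\le2t$.

(iii) Our proof does not cover singular distributions, for which
Lemmas~\ref{lem:phase} and~\ref{lem:average} are not available. Nor does it
cover the multi-channel chains studied in \cite{BAK,Shapiro}. There we expect
the same laws to hold when one of the Lyapunov exponents at zero energy
vanishes.

\appendix
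\section*{Appendix: Basic facts}
\setcounter{section}{1}
\setcounter{thm}{0}
\setcounter{equation}{0}

The statements below are known in one form or another. We include proofs of
the precise versions used above.

\begin{lem} \label{lem:inverse}
If $J=[k,l]$ has even cardinality, then $H_J$ is invertible. For even $k$,
\[
H_J^{-1}(x,y)=H_J^{-1}(y,x)=(-1)^{(y-x-1)/2}e^{S_x-S_y}
\qquad\mbox{if $x<y$, $x$ even, $y$ odd},
\]
and all other entries vanish. For odd $k$ the same holds with even and odd
interchanged and $S$ replaced by $-S$.
\end{lem}

\begin{proof}
Let $k$ be even. For odd $n$, \eqref{eq:S} gives
$a_ne^{S_{n+1}}=e^{S_n}=a_{n-1}e^{S_{n-1}}$. Hence $H_J$ maps the stated
$y$-th column to $\delta_y$ for every odd $y$. This determines the inverse,
because $H_J$ is symmetric and only connects the two sublattices, which have
equal size. The case of odd $k$ follows by a shift.
\end{proof}

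The next lemma is the upper half of Dyson's law. The counting argument goes
back to \cite{ER}; see \cite{KV,DMSS1} for the full asymptotics.

\begin{lem} \label{lem:dyson}
Let $\mathcal N(\Gamma)=\frac12\sum_{y=0,1}\EE\|\Pi_\Gamma\delta_y\|^2$. Then
$\limsup_{\Gamma\to\infty}\Gamma^2\mathcal N(\Gamma)\le\sigma^2$.
\end{lem}

\begin{proof}
Fix $K>0$ and $0<\varepsilon<1$, and put $h=(1-\varepsilon)\Gamma$. Given
$k$, let $J=[k,l]$ be the longest interval of even cardinality at most
$Kh^2/\sigma^2$ such that no entry of $H_J^{-1}$ exceeds $e^h$ in modulus. By
Lemma~\ref{lem:inverse}, the event that its right endpoint is $l$ depends
only on $a_k,\dots,a_{l+1}$. Start with $k=0$, delete the site $l+1$, and
repeat the construction from $l+2$. The resulting intervals have independent
lengths, whose laws depend only on the parity of the starting point.

Let $\tau$ be the first time at which a Brownian motion lies one unit below
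its running maximum. By L\'evy's theorem, $\EE\tau=1$. By
Lemma~\ref{lem:inverse} and Donsker's theorem, for either parity,
\[
\liminf_{\Gamma\to\infty}\sigma^2h^{-2}\,\EE|J|\ge\EE\min(\tau,K).
\]
None of the operators $H_J$ has spectrum in
$I=\{|E|<\sigma^2e^{-h}/(Kh^2)\}$, and for large $\Gamma$ this open interval
contains $[-e^{-\Gamma},e^{-\Gamma}]$. Let $n$ be the right endpoint of one of
our intervals. By interlacing, the number of eigenvalues of $H_{[0,n]}$ in
$I$ is at most the number of deleted sites. The normalized eigenvalue
counting measures converge weakly to the density of states. The law of large
numbers therefore gives
\[
\limsup_{\Gamma\to\infty}\Gamma^2\mathcal N(\Gamma)
\le\frac{\sigma^2}{(1-\varepsilon)^2\,\EE\min(\tau,K)}.
\]
Now let $\varepsilon\to0$ and $K\to\infty$.
\end{proof}

\begin{lem} \label{lem:trace}
Let $\Gamma\ge2$, and let $\Delta$ be an interval of cardinality
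$m(\Gamma)$. Then $\sum_{y\in\Delta}\|\Pi_\Gamma\delta_y\|^2\le Y$, where $Y$
depends only on $H_\Delta$ and $\EE Y\le C$.
\end{lem}

\begin{proof}
Let $\varepsilon=e^{-\Gamma}$ and
$F(E)=2\varepsilon^2/(E^2+\varepsilon^2)=2\varepsilon\,{\rm Im}(E-i\varepsilon)^{-1}$,
so that $\Pi_\Gamma\le F(H)$. The resolvents of $H$ and
$H_\Delta\oplus H_{\Delta^c}$ at $i\varepsilon$ differ by an operator of rank
at most $4$ and norm at most $2/\varepsilon$. Therefore
\[
|\tr(1_\Delta F(H)1_\Delta)-\tr F(H_\Delta)|\le16.
\]
Take $Y=\tr F(H_\Delta)+16$. Since $F\le2$ everywhere and
$F(E)\le2\varepsilon$ for $|E|>\sqrt\varepsilon$, we have
$\EE Y\le m(2\mathcal N(\Gamma/2)+2\varepsilon)+32$. This is bounded by
Lemma~\ref{lem:dyson}.
\end{proof}

Our last lemma uses a theorem of Neveu and Pitman \cite{NP}. A point $p$ is a
\emph{$1$-maximum} of $w$ if it maximizes $w$ on an interval
$[\alpha,\beta]\ni p$ with $w(\alpha),w(\beta)\le w(p)-1$. The $1$-minima are
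the $1$-maxima of $-w$. The pieces of the path between consecutive
$1$-extrema are called \emph{slopes}. For two-sided Brownian motion, the
theorem states that the $1$-extrema form a stationary renewal process of
intensity one, in which maxima and minima alternate. Under the Palm measure
the slopes are independent, up to their alternating signs. The height of a
slope is $1+\zeta$, where $\zeta$ is exponential with mean one, and its
length $L$ satisfies
\begin{equation} \label{eq:NP}
\EE(e^{-\lambda L}\mid\zeta)=\frac{\sqrt{2\lambda}}{\sinh\sqrt{2\lambda}}\,
\exp\big(-\zeta(\sqrt{2\lambda}\coth\sqrt{2\lambda}-1)\big).
\end{equation}

\begin{lem} \label{lem:bars}
The bars of standard two-sided Brownian motion satisfy \eqref{eq:intensity}.
\end{lem}

\begin{proof}
A bar is determined by its left endpoint, and both endpoints of a bar of
height larger than $1$ are $1$-extrema. Such bars thus have finite intensity.
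By stationarity and Brownian scaling, the intensity measure of
$(p,h,(p'-p)/h^2)$ has the form $dp\otimes h^{-3}dh\otimes\nu$ with a finite
measure $\nu$.

To find $\nu$, consider heights in $(1,1+\varepsilon)$. A slope with such a
height is almost surely a bar if both of its neighbors are higher than
$1+\varepsilon$. Conversely, a bar with such a height is either a slope, or
it begins with two consecutive slopes of height less than $1+\varepsilon$.
The exceptional cases have intensity $O(\varepsilon^2)$. Hence
\[
\int_1^{1+\varepsilon}\int e^{-\lambda h^2x}\,\nu(dx)\,\frac{dh}{h^3}
=\EE(e^{-\lambda L};\,\zeta<\varepsilon)+O(\varepsilon^2).
\]
Divide by $\varepsilon$ and let $\varepsilon\to0$. By \eqref{eq:NP} and
\eqref{eq:Z}, $\nu$ is the law of $Z$.
\end{proof}

\end{document}
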